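\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}

\newcommand{\Red}{\operatorname{Red}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bt}{\mathbf t}

\begin{document}

\title[Rigid modules and simple curves modulo twists]
{A bijection between rigid modules over hereditary algebras and simple curves modulo twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

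\begin{abstract}
For every acyclic quiver, and more generally every finite-dimensional hereditary algebra, we prove that the rigid indecomposable modules are in natural bijection with the simple curves in a marked disc, taken modulo a group generated by at most $\binom n2$ explicit twists. The proof determines the Hurwitz stabilizer of the simple reflections of an arbitrary Coxeter group. It follows that every dual Artin group is canonically isomorphic to the corresponding Artin group.
\end{abstract}

\maketitle

\section{Introduction}

A geometric model of a module category replaces modules by curves, so that questions about extensions become questions about crossings. For the path algebra of an acyclic quiver, such a model was proposed by K.-H.~Lee and K.~Lee \cite{LL}. A curve gives a word in the simple reflections and hence a real root, and the curves without self-crossings are meant to give the indecomposable modules $M$ that are \emph{rigid}, that is, satisfy $\Ext^1(M,M)=0$. Different curves may give the same module, which leads to the following problem.

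\begin{prob}\label{prob}
Let $R$ be a hereditary algebra. Find an explicit equivalence relation on simple curves whose classes are in natural bijection with the rigid indecomposable $R$-modules.
\end{prob}

A quiver is \emph{$2$-complete} if any two vertices are joined by at least two arrows. The main theorem of \cite{LL} says that no identification is needed for $2$-complete quivers with three vertices. Felikson and Tumarkin \cite{FT} extended this to all $2$-complete quivers, working with curves in a disc. For an arbitrary acyclic quiver, Nguyen \cite{Ng} proved that the simple curves in the disc give exactly the rigid indecomposable modules; see also \cite{Ho} for finite type. This identifies the image of the map from curves to modules. In this paper we identify its fibres.

Let $\mathcal Q$ be an acyclic quiver with vertices $1,\dots,n$, numbered so that every arrow $i\to j$ has $i<j$. Take a disc with marked points $p_1,\dots,p_n$ in convex position. Let $\Gamma$ be the set of isotopy classes of simple curves from a boundary point to a marked point, and let $\tau_{ij}$ be the half twist about the segment $p_ip_j$. Let $H_{\mathcal Q}$ be the group generated by
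\[
\tau_{ij}^2\quad\text{if there is no arrow $i\to j$},\qquad\quad
\tau_{ij}^3\quad\text{if there is exactly one}\qquad(i<j).
\]

\begin{Thm}\label{thm-intro}
For every acyclic quiver $\mathcal Q$, there is a natural bijection between the set of rigid indecomposable modules over its path algebra and the set of orbits $H_{\mathcal Q}\backslash\Gamma$.
\end{Thm}

The group $H_{\mathcal Q}$ is trivial exactly when $\mathcal Q$ is $2$-complete, so this contains the bijections of \cite{LL,FT}. We prove it for all finite-dimensional hereditary algebras, and also for complete exceptional sequences (Theorem \ref{thm-main}). This solves Problem \ref{prob}.

The curves of \cite{LL} lie on a double cover of the disc, and curves in the disc correspond to those which are invariant under the covering involution. Conjecture 2.4 of \cite{LL} does not impose this symmetry. We show in Proposition \ref{prop-counter} that the conjecture is false without it.

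Theorem \ref{thm-intro} comes from a statement about an arbitrary Coxeter group with Coxeter matrix $(m_{ij})$: the stabilizer of $(s_1,\dots,s_n)$ under the Hurwitz action is generated by the powers $\tau_{ij}^{m_{ij}}$ (Theorem \ref{thm-stab}). This has the following consequence.

\begin{Thm}\label{thm-dual}
For every Coxeter system of finite rank and every Coxeter element, the canonical epimorphism from the Artin group to the dual Artin group is an isomorphism.
\end{Thm}

This isomorphism has been conjectured in general; see \cite{OB} for an account. It was known for finite Coxeter groups \cite{Be03,BW}, affine ones \cite{MS}, those of rank three \cite{DPS}, certain combinations of these \cite{Re}, and those with all $m_{ij}\ge4$ \cite{OB}. The work closest to ours is that of O'Brien \cite{OB}. He considers the same group of twists, and shows that it accounts for the coincidences among simple curves when all $m_{ij}\geq 4$. He also reports related unpublished results of Kluitmann for $m_{ij}\ge3$. The Hurwitz stabilizer was studied in type $A$ by Catanese and Wajnryb \cite{CW} and in types $ADE$ by D\"orner; see \cite{Lo}.

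Our proof reduces the general case to rank three by induction on the peaks of a path in the Bruhat graph, and treats rank three on the Farey tessellation. The idea of removing peaks by Hurwitz moves is due to Baumeister, Dyer, Stump and Wegener \cite{BDSW}, who used it to prove transitivity. For finite groups, the interplay between the Bruhat order and noncrossing partitions that underlies Lemma \ref{lem-valley} was studied by Biane and Josuat-Verg\`es \cite{BJ}. The growth estimate in Lemma \ref{lem-farey} is the Markov-type estimate familiar from quivers with three vertices \cite{BBH}. The main external input is Theorem \ref{thm-prefix}. For Weyl groups of hereditary algebras it goes back to Hubery and Krause \cite{HK}, and in general it is proved in a recent preprint of Wegener \cite{We}.

\section{The Correspondence}

\subsection{Curves and twists}
Let $D$ be a closed disc with a base point $o\in\partial D$ and interior marked points $p_1,\dots,p_n$, such that $o,p_1,\dots,p_n$ are the consecutive vertices of a convex polygon. A \emph{simple curve} is an embedded path from $o$ to a marked point which otherwise avoids $\partial D$ and the marked points. Let $\Gamma$ be the set of their isotopy classes.

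A simple curve gives an element of $F=\pi_1(D\setminus\{p_1,\dots,p_n\},o)$: follow the curve, go once around its end point, and come back. This element determines the isotopy class, so we regard $\Gamma$ as a subset of $F$. The segments $op_i$ give free generators $x_i$ of $F$, and we orient the small loops so that $x_1\cdots x_n$ is the boundary loop. A \emph{system} is an $n$-tuple of simple curves that meet only at $o$, listed in the order in which they leave $o$, such as $\bx=(x_1,\dots,x_n)$. Let $\cS\subset F^n$ be the set of systems. The \emph{Hurwitz moves} on $n$-tuples in any group are
\[
h_i(\dots,y_i,y_{i+1},\dots)=(\dots,y_{i+1},\,y_{i+1}^{-1}y_iy_{i+1},\dots),\qquad 1\le i<n .
\]
They satisfy the braid relations.

We use the following classical facts (see \cite{Be06,FM}). Every simple curve is the first member of a system. The set $\cS$ is a single orbit under Hurwitz moves. The mapping class group $B_n$ of the marked disc acts simply transitively on $\cS$, and this action commutes with Hurwitz moves.

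An \emph{arc} is an isotopy class of embedded paths joining two different marked points. Two members $y=y_i$ and $y'=y_j$ of a system, with $i<j$, give an arc $a(y,y')$ by pushing $y\cup y'$ off $o$. The boundary of a neighbourhood of this arc is freely homotopic to $yy'$. Let $\tau_a\in B_n$ be the half twist about $a$, oriented so that
\begin{equation}\label{eq-twist}
\tau_{a(y_i,y_{i+1})}\,\by=h_i\by\qquad(\by\in\cS).
\end{equation}
The \emph{standard arc} $a_{ij}=a(x_i,x_j)$ is the segment $p_ip_j$, and $\tau_{ij}=\tau_{a_{ij}}$.

\subsection{The statement of the theorem}
Let $W$ be a Coxeter group with simple reflections $s_1,\dots,s_n$ and Coxeter matrix $(m_{ij})$, and put $c=s_1\cdots s_n$. Let $A$ be the Artin group, with generators $\mathsf s_1,\dots,\mathsf s_n$. Define $\pi:F\to W$ and $\pi_A:F\to A$ by $\pi(x_i)=s_i$ and $\pi_A(x_i)=\mathsf s_i$.

\begin{Def}
Let $H\subset B_n$ be the subgroup generated by the elements $\tau_{ij}^{m_{ij}}$ with $i<j$ and $m_{ij}<\infty$.
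\end{Def}

Now let $R$ be a finite-dimensional hereditary algebra over a field. Number its simple modules so that $\Ext^1(S_j,S_i)=0$ for $i\le j$, and let $W$ be its Weyl group, with $s_i$ the reflection in the class of $S_i$. For a path algebra, $m_{ij}$ is $2$, $3$ or $\infty$ according as there are $0$, $1$ or at least $2$ arrows $i\to j$, so that $H=H_{\mathcal Q}$. For $y\in\Gamma$, the positive root of the reflection $\pi(y)$ is the dimension vector of a unique rigid indecomposable module $M(y)$; see Theorem \ref{thm-HK}.

\begin{Thm}\label{thm-main}
Let $R$ be a finite-dimensional hereditary algebra. Every rigid indecomposable $R$-module is isomorphic to some $M(y)$, and for $y,y'\in\Gamma$ the following are equivalent:
\begin{enumerate}
\item $M(y)\cong M(y')$;
\item $y'\in Hy$;
\item $\pi_A(y)=\pi_A(y')$.
\end{enumerate}
Moreover, $\by\mapsto(M(y_1),\dots,M(y_n))$ induces a bijection from $H\backslash\cS$ to the set of isomorphism classes of complete exceptional sequences.
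\end{Thm}

\begin{Exa}
(1) For $n=2$, the simple curves form a sequence $(y_k)_{k\in\mathbb Z}$ which is shifted by $\tau_{12}$. For the quiver $1\to2$ there are three orbits of $\tau_{12}^3$, one for each indecomposable module.

(2) For the quiver of type $A_2^{(1)}$ with arrows $1\to2\to3$ and $1\to3$, the rigid indecomposable modules are the orbits of $\langle\tau_{12}^3,\tau_{23}^3,\tau_{13}^3\rangle$.

(3) If $m_{ij}<\infty$, then $\tau_{ij}^{m_{ij}}(x_i)\neq x_i$. Hence, for a path algebra, $y\mapsto M(y)$ is injective if and only if the quiver is $2$-complete.
\end{Exa}

\subsection{Curves on the Riemann surface}
The surface $\Sigma$ of \cite{LL} is made of two $n$-gons $G_1$ and $G_2$, each with edges labelled $T_1,\dots,T_n$ counterclockwise. Equally labelled edges are glued so that the counterclockwise direction in $G_1$ matches the clockwise direction in $G_2$. An \emph{admissible} curve runs from the corner of $G_1$ between $T_n$ and $T_1$ to the same corner of $G_2$. The labels of the edges it crosses must form a word for a reflection, in which no two consecutive letters are equal.

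Exchanging $G_1$ and $G_2$ defines an involution of $\Sigma$. After a neighbourhood of the vertices is removed, the quotient is $D$, and the marked points are the midpoints of the edges. The lifts of simple curves in $D$ are the invariant admissible curves without self-crossings, and the lift of $y$ spells $\pi(y)$. The half twist $\tau_{ij}$ lifts to the Dehn twist about the closed curve that crosses $T_i$ and $T_j$ once and no other edge. Thus Theorem \ref{thm-main} may be read on $\Sigma$ as a statement about invariant curves. The invariance cannot be dropped.

\begin{Prop}\label{prop-counter}
There are a connected acyclic quiver and an admissible curve on $\Sigma$ without self-crossings whose root is not the dimension vector of a rigid indecomposable module.
\end{Prop}

\begin{proof}
Take vertices $1,\dots,9$ and single arrows $1\to4$, $3\to6$, $6\to8$, $3\to8$, and $i\to9$ for $i=1,2,3,5,7$. Consider the word
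\[
1\;5\;4\;2\;1\;6\;7\;8\;3\;4\;5\;1\;2\;4\;8\;7\;6 .
\]
The letters $2,5,7$ commute with all letters of the word and occur twice each. The letters $1,4$ commute with $3,6,8$ and contribute $(s_1s_4)^3=1$. So the word represents $s_6s_8s_3s_8s_6$, whose root is $\alpha_3+2\alpha_6+\alpha_8$. In any representation $M$ of this dimension, $M_6\to M_8$ has a kernel and $M_3\to M_6$ has a cokernel. This gives a nonzero non-invertible endomorphism $M\to S_6\to M$. The endomorphism ring of a rigid indecomposable module is a division ring, so $M$ is not such a module.

To draw the curve, number its crossings with the edges $1,\dots,17$, its starting point $0$ and its end point $18$. Place these points counterclockwise as follows, where bars separate the corner and the edges $T_1,\dots,T_8$:
\begin{align*}
G_1:&\quad \phantom{1}0\mid 1,12,5\mid 4,13\mid 9\mid 14,3,10\mid 11,2\mid 17,6\mid 7,16\mid 15,8,\\
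G_2:&\quad 18\mid 5,12,1\mid 13,4\mid 9\mid 10,3,14\mid 2,11\mid 6,17\mid 16,7\mid 8,15 .
\end{align*}
The two orders on each edge are opposite, as the gluing requires. Join $2k$ to $2k+1$ in $G_1$, and $2k+1$ to $2k+2$ in $G_2$, for $0\le k\le8$. In each row no two of these pairs interlace, so the chords can be drawn disjointly.
\end{proof}

\section{Preliminaries}

\subsection{Reflection factorizations}
Let $T$ be the set of reflections of $W$ and $\ell$ the length function. Let $|w|$ be the least number of reflections with product $w$, and let $\Red(w)\subset T^{|w|}$ be the set of such shortest factorizations. Write $u\le w$ if $|u|+|u^{-1}w|=|w|$; in that case also $u^{-1}w\le w$. A product of $k$ distinct simple reflections has reflection length $k$ \cite{BDSW}.

We recall Dyer's results \cite[\S3]{Dy} on a subgroup $W'$ generated by reflections. Its \emph{canonical generators} are the $t\in T\cap W'$ such that $\ell(tt')>\ell(t)$ for all other $t'\in T\cap W'$. They make $W'$ a Coxeter group with set of reflections $T\cap W'$ and length function $\ell'$. Every coset $wW'$ has a unique shortest element $g$, and
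\begin{equation}\label{eq-dyer}
\ell(gut)<\ell(gu)\iff\ell'(ut)<\ell'(u)\qquad(u\in W',\ t\in T\cap W').
\end{equation}
In particular, $\ell$ is strictly increasing along the Bruhat order of $W'$.

For $w\le c$, let $P(w)$ be the subgroup generated by the reflections $t\le w$.

\begin{Thm}[{\cite[Main Theorem]{We}}]\label{thm-prefix}
Let $w\le c$. Then $P(w)$ is generated by the entries of any element of $\Red(w)$. It has $|w|$ canonical generators, and $w$ is their product in a suitable order. The Hurwitz moves act transitively on $\Red(w)$.
\end{Thm}

Transitivity for $w=c$ is due to Igusa and Schiffler \cite{IS}. It shows that $\pi(\cS)=\Red(c)$ and $\pi(\Gamma)=\{t\in T:t\le c\}$. The link with modules is the following theorem, which builds on \cite{CB,IS}.

\begin{Thm}[{\cite[Proposition 4.6]{HK}}]\label{thm-HK}
Let $W$ be the Weyl group of a finite-dimensional hereditary algebra. Sending a module to the reflection in its dimension vector gives a bijection from the isomorphism classes of rigid indecomposable modules to the reflections $t\le c$. It also gives a bijection from the isomorphism classes of complete exceptional sequences to $\Red(c)$.
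\end{Thm}

\subsection{Peaks and valleys}
For $u\le v\le c$, a factorization $(t_1,\dots,t_k)\in\Red(u^{-1}v)$ is the same as a maximal chain $u=w_0<\dots<w_k=v$, where $w_i=ut_1\cdots t_i$. The chain has a \emph{peak} at $i$, where $0<i<k$, if $\ell(w_i)$ exceeds both $\ell(w_{i-1})$ and $\ell(w_{i+1})$. A chain without peaks is a \emph{valley}.

\begin{Lem}\label{lem-valley}
Let $u\le v\le c$ and $z=u^{-1}v$, and let $g$ be the shortest element of $uP(z)$. The canonical generators $r_1,\dots,r_k$ of $P(z)$ can be numbered so that, for some $0\le d\le k$,
\[
z=r_1\cdots r_k,\qquad u=g\,r_d\cdots r_1,\qquad v=g\,r_{d+1}\cdots r_k .
\]
The valleys from $u$ to $v$ are the chains that first delete the letters $r_1,\dots,r_d$ one at a time, in any order, and then insert the letters $r_{d+1},\dots,r_k$ one at a time, in any order.
\end{Lem}

\begin{proof}
By Theorem \ref{thm-prefix} and \eqref{eq-dyer}, we may work in $P(v)$ and assume $v=c$. Write $c=gq_1\cdots q_e$, where $q_1\cdots q_e$ is a reduced word in the canonical generators of $P(z)$. Put $v_i=gq_1\cdots q_i$ and $z_i=u^{-1}v_i$. By \eqref{eq-dyer} we have $\ell(v_{i-1})<\ell(v_i)$. By the strong exchange property, each $v_{i-1}$ arises from $v_i$ by deleting one letter of the word $s_1\cdots s_n$. Hence $|v_i|=n-e+i$. It follows that $|q_1\cdots q_e|=e$, so the $q_i$ are distinct.

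We claim that $z_i$ is a product of the canonical generators of $P(z)$ other than $q_{i+1},\dots,q_e$, each taken once. This holds for $i=e$. Suppose that it holds for some $i\geq1$. Then $q_i$ is a letter of $z_i$, so $|z_{i-1}|=|z_iq_i|=k-e+i-1$. Since $|u|=n-k$, we get $|u|+|z_{i-1}|=|v_{i-1}|$, and thus $z_{i-1}\le v_{i-1}$. So $z_{i-1}$ lies in the standard parabolic subgroup $P(v_{i-1})$. This subgroup does not contain $v_i$, and so it does not contain $q_i$. Therefore $\ell(z_{i-1}q_i)>\ell(z_{i-1})$. By \eqref{eq-dyer}, $z_i$ has a reduced word in $P(z)$ that ends with $q_i$. This proves the claim for $i-1$.

Now $z=z_0q_1\cdots q_e$ and $u=gz_0^{-1}$, which gives the required numbering with $d=k-e$.

A valley first descends and then ascends. By \eqref{eq-dyer} and strong exchange in $P(z)$, its lowest element is $g$ times a common subword of $r_d\cdots r_1$ and $r_{d+1}\cdots r_k$. So the lowest element is $g$, and each step deletes or inserts one letter. Conversely, such deletions and insertions form a sequence of $k$ reflections with product $z$, and the resulting chain has no peak.
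\end{proof}

\begin{Lem}\label{lem-dihedral}
Let $w\le c$ with $|w|=2$, and let $t\le w$ be a reflection that is not a canonical generator of $P(w)$. Then $w$, both canonical generators of $P(w)$, and at least one of the reflections $tw$ and $wt$ are shorter than $t$.
\end{Lem}

\begin{proof}
Write $w=rr'$ with $r,r'$ canonical. A reduced word for $t$ in $P(w)$ alternates between $r$ and $r'$ and has at least three letters. It contains $r$, $r'$ and $rr'$ as proper subwords. Deleting its last two letters gives $tw$ or $tw^{-1}=wt$. Now apply \eqref{eq-dyer}.
\end{proof}

\section{Systems of curves and the rank 3 case}

\subsection{The stabilizer}
A pair of group elements is fixed by the $m$-th power of the Hurwitz move exactly when it satisfies the braid relation of length $m$. Apply this and \eqref{eq-twist} to a system that begins with $x_i,x_j$. Since the members of a system generate $F$, we obtain
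\begin{equation}\label{eq-inv}
\pi_A\circ\varphi=\pi_A\quad\text{and}\quad\pi\circ\varphi=\pi\qquad(\varphi\in H).
\end{equation}

\begin{Thm}\label{thm-stab}
For every Coxeter system of finite rank, $\pi$ induces a bijection $H\backslash\cS\to\Red(c)$.
\end{Thm}

We prove this for $n=3$ in the present section and in general in Section \ref{sec-proof}. First we deduce the theorems stated earlier.

\begin{proof}[Proof of Theorems \ref{thm-intro}, \ref{thm-dual} and \ref{thm-main}]
Let $W$ be arbitrary, and let $y,y'\in\Gamma$ satisfy $\pi(y)=\pi(y')=t$. Extend $y$ and $y'$ to systems $\by$ and $\by'$ with these first members. By Theorem \ref{thm-prefix} for $tc$, we can apply $h_2,\dots,h_{n-1}$ and their inverses to $\by'$ so that $\pi(\by')=\pi(\by)$. Theorem \ref{thm-stab} then gives $y'\in Hy$. Together with \eqref{eq-inv}, this shows
\begin{equation}\label{eq-equiv}
\pi(y)=\pi(y')\iff y'\in Hy\iff\pi_A(y)=\pi_A(y').
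\end{equation}
Theorems \ref{thm-intro} and \ref{thm-main} follow from this and Theorems \ref{thm-HK} and \ref{thm-stab}.

The dual Artin group $A^\vee$ has a generator $[t]$ for each reflection $t\le c$. It has a relation $[t][t']=[t'][t'tt']$ whenever $t,t'$ are consecutive entries of an element of $\Red(c)$. The canonical epimorphism $\psi:A\to A^\vee$ sends $\mathsf s_i$ to $[s_i]$; see \cite[\S2]{OB}, where the following step also appears. By \eqref{eq-equiv}, the rule $[\pi(y)]\mapsto\pi_A(y)$, for $y\in\Gamma$, is well defined. It respects the relations, because every element of $\Red(c)$ lifts to a system. So it defines a homomorphism $A^\vee\to A$ that is left inverse to $\psi$, and Theorem \ref{thm-dual} follows.
\end{proof}

We will use the following language. A \emph{Hurwitz set} is a set $X$ with permutations $h_1,\dots,h_{n-1}$ that satisfy the braid relations, together with an equivariant map $\pi:X\to\Red(c)$. Our main example is $H\backslash\cS$, on which the $h_i$ act transitively. For $K\subset\{1,\dots,n-1\}$, a \emph{$K$-residue} is an orbit of $\langle h_i:i\in K\rangle$. An \emph{$i$-panel} is an $\{i\}$-residue. By Theorem \ref{thm-prefix}, the $K$-residue of a chain $1=w_0<\dots<w_n=c$ in $\Red(c)$ consists of all maximal chains with the same $w_i$ for $i\notin K$.

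Each residue of $X$ maps onto a residue of $\Red(c)$. We call it \emph{closed} if this map is bijective. Let $\xi\in X$ lie over $(t_1,\dots,t_n)$, and let $m$ be the order of $t_it_{i+1}$. Then the $i$-panel of $\xi$ is closed if and only if $m=\infty$ or $h_i^m\xi=\xi$.

For the rest of this section, let $n=3$.

\subsection{Arcs of finite order}
The arcs in a disc with three marked points are the vertices of the Farey tessellation (see \cite{FM}). Its triangles are the triples $a(y_1,y_2)$, $a(y_2,y_3)$, $a(y_1,y_3)$ with $\by\in\cS$. The group $B_3$ acts transitively on pairs consisting of a triangle and one of its vertices. The neighbours of an arc $a$ form a sequence indexed by $\mathbb Z$, in which consecutive terms span a triangle with $a$, and $\tau_a$ shifts this sequence by one step. Explicitly, if $h_1^k(y_0,y_1,y)=(y_k,y_{k+1},y)$, then the neighbours of $a(y_0,y_1)$ are the arcs $a(y_k,y)$.

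Use the geometric representation of $W$, normalized by $(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. For $a=a(y,y')$, put $\lambda(a)=|(\beta,\beta')|$, where $\beta,\beta'$ are the roots of $\pi(y),\pi(y')$. Let $m(a)$ be the order of $\pi(yy')$. The trace of $\pi(yy')$ is $\lambda(a)^2-1$, so both numbers depend only on $a$. By \eqref{eq-inv} they are $H$-invariant. If $\lambda(a)\ge2$, then $m(a)=\infty$.

If $\beta_k$ is the root of $\pi(y_k)$, then $\beta_{k+1}=\pm(\beta_{k-1}-(\beta_{k-1},\beta_k)\beta_k)$. Hence, for adjacent triangles $\{p,q,r\}$ and $\{p,q,r'\}$,
\begin{equation}\label{eq-markov}
\lambda(r')\ge\lambda(p)\lambda(q)-\lambda(r).
\end{equation}

\begin{Lem}\label{lem-farey}
If $m(a)<\infty$, then $\tau_a^{m(a)}\in H$.
\end{Lem}

\begin{proof}
Let $\cA$ be the union of the $H$-orbits of the standard arcs $a_{ij}$ with $m_{ij}<\infty$. For $a\in\cA$ we have $\lambda(a)=2\cos(\pi/m(a))<2$ and $\tau_a^{m(a)}\in H$. Call an arc $a$ \emph{good} if $a\in\cA$ or $\lambda(a)\ge2$. This property is $H$-invariant, and the standard arcs have it. It suffices to prove that all arcs are good. Write $\sim$ for equivalence under $H$.

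Let $\{p,q,r\}$ and $\{p,q,r'\}$ be adjacent triangles. We note two facts.
\begin{enumerate}
\item[(a)] If $p\in\cA$ and $\lambda(p)=0$, then $r'\sim r$. Indeed, $r'=\tau_p^{\pm2}r$.
\item[(b)] If $p,r\in\cA$, $\lambda(p)=1$ and $\lambda(r)=0$, then $r'\sim q$. Indeed, let $r,q,r',r'',q''$ be consecutive neighbours of $p$. Since $\tau_p^3\in H$, we have $r''\sim r$ and $q''\sim q$. Then (a), applied at $r''$, gives $r'\sim q''$.
\end{enumerate}

\emph{Step 1: every neighbour of an arc in $\cA$ is good.} We may assume that this arc $a$ is standard. By the cyclic symmetry of the three marked points, we may take $a=a_{12}$. Put $m=m_{12}$ and $U_j=\sin(j\pi/m)/\sin(\pi/m)$. Number the neighbours $b_j$ of $a$ so that $b_{-1}=a_{13}$ and $b_0=a_{23}$. Then $b_{j+m}\sim b_j$. The positive roots of $\langle s_1,s_2\rangle$ are, in order, $U_j\alpha_1+U_{j+1}\alpha_2$. Pairing them with $\alpha_3$ gives
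\[
\lambda(b_j)=U_{j+1}\lambda(b_0)+U_j\lambda(b_{-1})\qquad(0\le j\le m-1).
\]
This description is unchanged when $b_j$ is renamed $b_{-1-j}$, so we may assume $\lambda(b_0)\ge\lambda(b_{-1})$. Each of these two numbers is $0$, $1$ or at least $\sqrt2$. We must treat $b_j$ for $1\le j\le m-2$.

If $\lambda(b_{-1})\ge1$, then $\lambda(b_j)\ge2$. If $\lambda(b_0)=0$, then $\lambda(b_j)=0$ for all $j$, and (a) shows inductively that $b_j\in\cA$.

Suppose finally that $\lambda(b_{-1})=0$ and $\lambda(b_0)\ge1$. By (a), $b_{m-2}\sim b_{-2}\sim b_0$, so $b_{m-2}$ is good. For $1\le j\le m-3$ we have $m\ge4$ and $U_{j+1}\ge U_2\ge\sqrt2$. So $\lambda(b_j)\geq2$ unless $\lambda(b_0)=1$. In that case, apply (b) with $q=a$, $r=b_{-1}$, and $p=b_0$ or $p=b_{-2}$. This gives $b_1\sim a$ and $b_{m-3}\sim b_{-3}\sim a$. For the remaining indices $2\le j\le m-4$ we have $m\ge6$ and $\lambda(b_j)\ge U_3\ge2$.

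\emph{Step 2: every arc is good.} Let $\Omega$ consist of the standard triangle and all triangles with a vertex in $\cA$. By Step 1, their vertices are good. Suppose that some arc is not good. Take a shortest sequence of successively adjacent triangles $\Delta_0,\dots,\Delta_k$ from $\Omega$ to a triangle containing that arc. Then $k\ge1$ and $\Delta_1\notin\Omega$.

The two common vertices of $\Delta_0$ and $\Delta_1$ are good and not in $\cA$, so they have $\lambda\ge2$. The third vertex of $\Delta_0$ is standard or in $\cA$, so it has $\lambda\le2$. By \eqref{eq-markov}, the new vertex of $\Delta_1$ maximizes $\lambda$ on $\Delta_1$. The new vertex of $\Delta_i$ belongs to $\Delta_{i+1}$. So \eqref{eq-markov} shows by induction that $\lambda\ge2$ on every $\Delta_i$ with $i\geq1$, with the maximum at the new vertex. This is a contradiction.
\end{proof}

\subsection{Hexagons}
Let $\mathcal G$ be the bipartite graph whose vertices are the elements $w\le c$ with $|w|\in\{1,2\}$, joined when they are comparable. The edges of $\mathcal G$ are the elements of $\Red(c)$, and its vertices correspond to the panels. Each $\bt=(t_1,t_2,t_3)\in\Red(c)$ gives a \emph{hexagon} in $\mathcal G$ with consecutive vertices
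\[
t_1,\quad t_1t_2,\quad t_2,\quad t_2t_3,\quad t_3,\quad t_1t_3 .
\]
Its consecutive edges are
\begin{equation}\label{eq-hex}
\bt,\quad h_1\bt,\quad h_2h_1\bt,\quad h_1h_2h_1\bt=h_2h_1h_2\bt,\quad h_1h_2\bt,\quad h_2\bt .
\end{equation}

\begin{Lem}\label{lem-hex}
The graph $\mathcal G$ becomes simply connected when a disc is attached along every hexagon.
\end{Lem}

\begin{proof}
The graph is connected by Hurwitz transitivity. Put $f(t)=3^{\ell(t)}$ for a reflection $t$. For $|w|=2$, put $f(w)=f(r)+f(r')$, where $r,r'$ are the canonical generators of $P(w)$. By Lemma \ref{lem-dihedral}, on an edge $t<w$ we have $f(t)<f(w)$ if $t$ is canonical in $P(w)$, and $f(t)>f(w)$ otherwise. Consequently
\begin{equation}\label{eq-f}
f(qq')\le f(q)+f(q')\qquad\text{for reflections $q\neq q'$ with }qq'\le c .
\end{equation}
A vertex $w$ with $|w|=2$ and $\ell(w)<\ell(c)$ is a subword of $c$, by strong exchange. So the vertices with $f\le6$ span the hexagon of $(s_1,s_2,s_3)$.

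Let $v$ be a vertex with $f(v)>6$, and take two different neighbours of $v$ with smaller values of $f$. We will find a hexagon through $v$ and these neighbours on which $f$ is largest only at $v$. Any closed path can then be pushed off its highest vertices, one at a time, until it lies in the hexagon of $(s_1,s_2,s_3)$. This will prove the lemma.

\emph{Case 1: $|v|=2$.} The two neighbours are the canonical generators, say $v=r_1r_2$. Put $t=v^{-1}c$, $t'=r_2tr_2$ and $t''=r_1t'r_1$. Then
\[
(r_1,r_2,t),\qquad(r_1,t',r_2),\qquad(t'',r_1,r_2)
\]
belong to $\Red(c)$. As $v$ is not a subword of $c$, we have $\ell(vt)<\ell(v)$. So $r_1r_2$ sends the positive root $\beta$ of $t$ to a negative root.

If $r_2\beta<0$, then $r_2$ is not canonical in $P(r_2t)$, and by Lemma \ref{lem-dihedral} one of $t,t'$ is shorter than $r_2$. Otherwise $r_2\beta$ is the positive root of $t'$, and $r_1$ makes it negative. Then $r_1$ is not canonical in $P(r_1t')$, and one of $t',t''$ is shorter than $r_1$.

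In either case, one of the three factorizations consists of $r_1$, $r_2$ and a reflection $q$ that is shorter than some $r_i$, where $r_i$ is not canonical in $\langle r_i,q\rangle$. Consider its hexagon. The three reflections in it have $f<f(v)$. The vertex between $r_i$ and $q$ has $f<f(r_i)$. By \eqref{eq-f}, the vertex between $r_{3-i}$ and $q$ has $f\le f(r_{3-i})+f(q)<f(v)$.

\emph{Case 2: $v=t$ is a reflection.} Write the two neighbours as $tq_1$ and $tq_2$. By Lemma \ref{lem-dihedral}, both are shorter than $t$. Apply Lemma \ref{lem-valley} to $t\le c$. By \eqref{eq-dyer} we must have $d=2$ and $\{q_1,q_2\}=\{r_1,r_1r_2r_1\}$. So we can number the $q_i$ so that $tc=q_2q_1$ and $\ell(q_1)\le\ell(q_2)$. (If $r_1$ and $r_2$ commute, either numbering has product $tc$. If they do not, $r_1$ is shorter than $r_1r_2r_1$.) With $q_i'=tq_it$, the triples
\[
(t,q_2,q_1),\qquad(q_2',t,q_1),\qquad(q_2',q_1',t)
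\]
belong to $\Red(c)$. The hexagon of each contains $tq_1$, $t$ and $tq_2$.

By Lemma \ref{lem-dihedral}, for each $i$ one of $q_i,q_i'$ is shorter than $t$. If $q_2$ is shorter than $t$, then so is $q_1$. Hence, in one of the three triples, both entries other than $t$ are shorter than $t$. By \eqref{eq-f}, the sixth vertex of that hexagon also has $f<f(t)$.
\end{proof}

\begin{Prop}\label{prop-rank3}
Theorem \ref{thm-stab} holds for $n=3$. Consequently, the Hurwitz stabilizer of $(s_1,s_2,s_3)$ is generated by
\begin{equation}\label{eq-gens}
h_1^{m_{12}},\qquad h_2^{m_{23}},\qquad h_2^{-1}h_1^{m_{13}}h_2=h_1h_2^{m_{13}}h_1^{-1},
\end{equation}
where elements with an infinite exponent are omitted.
\end{Prop}

\begin{proof}
Let $X=H\backslash\cS$. By Lemma \ref{lem-farey} and \eqref{eq-twist}, all panels of $X$ are closed. So the connected graph whose vertices are the panels of $X$ and whose edges are the elements of $X$ is a covering of $\mathcal G$. By \eqref{eq-hex} and the braid relation, every lift of a hexagon is a closed path. By Lemma \ref{lem-hex}, the covering has degree one.

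The elements \eqref{eq-gens} act on $\bx$ as $\tau_{12}^{m_{12}}$, $\tau_{23}^{m_{23}}$ and $\tau_{13}^{m_{13}}$ do. The second assertion follows, because the two actions on $\cS$ commute and are simply transitive.
\end{proof}

We will use this in the following form.

\begin{Cor}\label{cor-rank3}
Let $n\geq3$ be arbitrary, and let $\xi$ be an element of a Hurwitz set. Suppose that the entries $r_1,r_2,r_3$ of $\pi(\xi)$ in positions $i,i+1,i+2$ are the canonical generators of $P(r_1r_2r_3)$. Then the $\{i,i+1\}$-residue of $\xi$ is closed, provided that the following three panels are closed:
\begin{enumerate}
\item the $i$-panel of $\xi$;
\item the $(i+1)$-panel of $\xi$, or the $i$-panel of $h_{i+1}h_i\xi$;
\item the $i$-panel of $h_{i+1}\xi$, or the $(i+1)$-panel of $h_i^{-1}\xi$.
\end{enumerate}
\end{Cor}

\begin{proof}
These panels are those of the pairs $(r_1,r_2)$, $(r_2,r_3)$ and $(r_1,r_3)$, respectively. Since $(h_{i+1}h_i)^{-1}h_i(h_{i+1}h_i)=h_{i+1}$, the hypotheses say that the elements \eqref{eq-gens} for the Coxeter group $P(r_1r_2r_3)$ fix $\xi$. So the whole stabilizer of $\pi(\xi)$ in $\langle h_i,h_{i+1}\rangle$ fixes $\xi$.
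\end{proof}

\section{Proof of Theorem \ref{thm-stab}}\label{sec-proof}

For $n\le2$ the theorem is immediate, so let $n\ge3$. Put $X=H\backslash\cS$. We regard an element $C\in\Red(c)$ as a chain $1=w_0<\dots<w_n=c$, and define its \emph{weight} by
\[
\omega(C)=\sum_{i\text{ a peak of }C}3^{\ell(w_i)}\in\mathbb Z_{\ge0}.
\]
A chain in a given $K$-residue will be called \emph{reduced} in that residue if it has no peak in $K$.

\begin{Lem}\label{lem-weight}
Every residue of $\Red(c)$ contains reduced chains. These all have the same peaks and the same weight, and every other chain of the residue has larger weight. Any two reduced chains are joined by a sequence of reduced chains in which consecutive terms share a panel of the residue.
\end{Lem}

\begin{proof}
Each maximal run of consecutive elements of $K$ is the interior of a segment $w_a<\dots<w_b$ with fixed ends. A chain is reduced when all these segments are valleys. By Lemma \ref{lem-valley}, valleys from $w_a$ to $w_b$ exist, and they all have the same pattern of descents and ascents. They are connected by exchanging two consecutive deletions or two consecutive insertions. It remains to show that the weight drops when a segment with an interior peak is replaced by a valley.

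Let $L$ be the largest length of an interior peak. The replacement removes all interior peaks, and it can create new peaks only at $a$ and $b$. If it creates one at $a$, then the old segment began with an ascent, so $\ell(w_a)<L$. The same holds at $b$. Hence the weight changes by at most $2\cdot3^{L-1}-3^L<0$.
\end{proof}

Let $\mathcal U_N$ be the set of chains of weight at most $N$. We construct, by induction on $N$, compatible maps $\theta:\mathcal U_N\to X$ with $\pi\circ\theta=\mathrm{id}$ and with the following property.
\begin{quote}
$(\ast_N)$\quad For every $i$ and every $i$-panel $\mathcal P$ of $\Red(c)$ that meets $\mathcal U_N$, the set $\theta(\mathcal P\cap\mathcal U_N)$ lies in one closed $i$-panel of $X$.
\end{quote}
This will give a section $\theta:\Red(c)\to X$ that commutes with all $h_i$. Since $X$ is a single orbit, $\theta$ is then surjective, and so $\pi$ is bijective.

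\subsection{The case $N=0$}
For $J\subset\{1,\dots,n\}$, let $x_J$ be the product of the $x_j$ with $j\in J$, in increasing order. By Lemma \ref{lem-valley} for $1\le c$, the chains of weight $0$ correspond to the orderings $(j_1,\dots,j_n)$ of $\{1,\dots,n\}$, through $w_i=\pi(x_{J_i})$ with $J_i=\{j_1,\dots,j_i\}$. For $j\notin J$, put
\[
y(J,j)=x_J^{-1}x_{J\cup\{j\}} .
\]
This element depends only on $j$ and on the members of $J$ larger than $j$. Attach to an ordering the tuple $(y(J_0,j_1),\dots,y(J_{n-1},j_n))$.

Suppose that $j_i<j_{i+1}$, and exchange these two terms. The new $i$-th entry of the tuple is the old $(i+1)$-st entry, and the product of the two entries is unchanged. So the tuple changes by $h_i$. The increasing ordering gives $\bx$, so all these tuples are systems. Let $\theta$ send a chain of weight $0$ to the class of its system. Two different chains of weight $0$ in one $i$-panel differ by such an exchange, so their images lie in one $i$-panel.

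We prove by induction on $i$ that these $i$-panels are closed. A $1$-panel contains a system that begins with $x_j,x_k$, where $j<k$. It is closed by \eqref{eq-twist} and the definition of $H$.

Let $i\ge2$, and fix an ordering. Put $J=J_{i-2}$, and let $j<k<l$ be the terms in positions $i-1,i,i+1$, rearranged increasingly. Let $\xi$ be the element of $X$ attached to the rearranged ordering. It lies in the same $\{i-1,i\}$-residue as the element attached to the given ordering. The three relevant entries of $\pi(\xi)$ are the images of $y(J,j)$, $y(J,k)$ and $y(J,l)$. Each is the first step of an ascending valley from $w_{i-2}$ to $w_{i+1}$. By Lemma \ref{lem-valley}, they are therefore the canonical generators of $P(w_{i-2}^{-1}w_{i+1})$.

The elements $\xi$, $h_ih_{i-1}\xi$ and $h_i\xi$ are attached to the arrangements $(j,k,l)$, $(k,l,j)$ and $(j,l,k)$. Their $(i-1)$-panels are closed by induction. By Corollary \ref{cor-rank3}, the $\{i-1,i\}$-residue of $\xi$ is closed, and hence so are its $i$-panels. This proves $(\ast_0)$.

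\subsection{The case $N>0$}
Assume that $\theta$ is defined on $\mathcal U_{N-1}$ and satisfies $(\ast_{N-1})$.

\begin{Lem}\label{lem-residue}
Let $i\ne j$, and let $\mathcal R$ be an $\{i,j\}$-residue of $\Red(c)$ that meets $\mathcal U_{N-1}$. Then $\theta(\mathcal R\cap\mathcal U_{N-1})$ lies in one closed $\{i,j\}$-residue $\widehat{\mathcal R}$ of $X$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem-weight}, all reduced chains of $\mathcal R$ lie in $\mathcal U_{N-1}$, and they are connected to each other through panels. Any other chain of $\mathcal R$ has a peak at $i$ or $j$, so it shares a panel of $\mathcal R$ with a chain of smaller weight. By $(\ast_{N-1})$, it follows that $\theta(\mathcal R\cap\mathcal U_{N-1})$ lies in one residue $\widehat{\mathcal R}$. We show that this residue is closed.

Suppose that $|i-j|\ge2$. Then $\mathcal R$ is a product of two panels. So the stabilizer of a reduced chain $C$ in $\langle h_i,h_j\rangle$ is generated by a power of $h_i$ and a power of $h_j$. Both fix $\theta(C)$, by $(\ast_{N-1})$.

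Suppose instead that $j=i+1$. Let $r_1,r_2,r_3$ and $d$ be given by Lemma \ref{lem-valley} for $w_{i-1}\le w_{i+2}$. The chain $C\in\mathcal R$ with entries $(r_1,r_2,r_3)$ is reduced. Put $\xi=\theta(C)$. Its $i$-panel and its $(i+1)$-panel are closed.

If $d\le1$, then $h_{i+1}C$, which has entries $(r_1,r_3,r_3r_2r_3)$, is also reduced. By $(\ast_{N-1})$, we have $\theta(h_{i+1}C)=h_{i+1}\xi$, and the $i$-panel of this element is closed. If $d\ge2$, then $h_i^{-1}C$, which has entries $(r_1r_2r_1,r_1,r_3)$, is reduced. In the same way, the $(i+1)$-panel of $h_i^{-1}\xi$ is closed. In both cases Corollary \ref{cor-rank3} applies.
\end{proof}

Let $C$ be a chain of weight $N$, and let $i$ be a peak of $C$. By Lemma \ref{lem-weight}, the $i$-panel of $C$ meets $\mathcal U_{N-1}$. So $(\ast_{N-1})$ provides a closed $i$-panel of $X$ above it. Define $\theta(C)$ to be the element of that panel which lies over $C$.

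For every $j\ne i$, this element lies in $\widehat{\mathcal R}$, where $\mathcal R$ is the $\{i,j\}$-residue of $C$. If $j$ is another peak of $C$, then the element defined using $j$ also lies in $\widehat{\mathcal R}$. Since $\widehat{\mathcal R}$ is closed, the two elements agree. Thus $\theta(C)$ does not depend on the chosen peak.

It remains to verify $(\ast_N)$ for an $i$-panel $\mathcal P$ that meets $\mathcal U_N$.

Suppose first that $\mathcal P$ meets $\mathcal U_{N-1}$. Then a chain of weight $N$ in $\mathcal P$ is not reduced in $\mathcal P$, so it has a peak at $i$. By definition, its image lies in the closed panel given by $(\ast_{N-1})$.

Otherwise, $\mathcal P\cap\mathcal U_N$ consists of the reduced chains of $\mathcal P$. They have weight $N>0$, so they have a common peak $j\ne i$. Let $\mathcal R$ be the $\{i,j\}$-residue containing $\mathcal P$. It meets $\mathcal U_{N-1}$, and we saw above that $\theta(\mathcal P\cap\mathcal U_N)\subset\widehat{\mathcal R}$. Since $\widehat{\mathcal R}$ is closed, its elements over $\mathcal P$ form one closed $i$-panel.

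Hence $(\ast_N)$ holds for all $N$, and Theorem \ref{thm-stab} is proved. \qed

\end{document}
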